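\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}

\begin{document}
\title[Non-uniqueness for inhomogeneous NS equations]
{Non-uniqueness of finite energy solutions to the 2-D incompressible inhomogeneous Navier-Stokes equations with density in $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finite energy weak solutions of the two-dimensional incompressible inhomogeneous Navier-Stokes equations are known to be unique when the density is bounded from above and below. We prove that the upper bound cannot be replaced by an $L^p$ bound for any $p<\infty$. For each such $p$ we give explicit radial data, with $\rho_0\ge1$, $\rho_0-1\in L^p$ and $u_0\in H^s$ for some $s>0$, which generate a continuum of solutions. There is no external force, and all the solutions satisfy the energy equality. They branch off a self-similar vortex with a heavy core. Its spectral instability is proved, without computer assistance, from the asymptotics of a Fredholm determinant.
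\end{abstract}
\maketitle

\section{Introduction}

We study the uniqueness problem for the system
\begin{equation}\label{INS}
\left\{\begin{array}{l}
\p_t\rho+\dive(\rho u)=0,\qquad (t,x)\in\R^+\times\R^2,\\
\p_t(\rho u)+\dive(\rho u\otimes u)-\Delta u+\na\Pi=0,\\
\dive u=0,\\
(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).
\end{array}\right.
\end{equation}
It governs the density $\rho$, the velocity $u$ and the pressure $\Pi$ of an incompressible fluid of viscosity one.

Weak solutions of finite energy go back to Kazhikhov \cite{Ka} and Lions \cite{Lions}, and unique solutions for smooth data to Lady\v zenskaja and Solonnikov \cite{LS}. Much of the later work aims at uniqueness without regularity of the density. Danchin and Mucha \cite{DM1} obtained it for bounded densities and regular velocities. Huang, Paicu and Zhang \cite{HPZ} constructed global solutions for $\rho_0^{-1}-1\in L^\infty$ and $u_0$ in a critical Besov space, under a nonlinear smallness condition. They proved uniqueness when $u_0$ is slightly more regular. In dimension two, Paicu, Zhang and Zhang \cite{PZZ} removed all smallness assumptions for $u_0\in H^s$, $s>0$. Finally, Hao, Shao, Wei and Zhang \cite{HSWZ} showed that Lions' weak solution is unique whenever
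\begin{equation}\label{bdd}
0<\inf\rho_0\le\sup\rho_0<\infty\quad\text{and}\quad u_0\in L^2(\R^2).
\end{equation}
In several situations the lower bound in \eqref{bdd} can be dropped, see \cite{DM2,Vio}. The upper bound is assumed in all these works. Yet neither the energy inequality nor the conservation of the $L^p$ norms of the density requires it, and one may ask whether uniqueness does. Li \cite{Li} recently obtained non-unique weak solutions outside the class of bounded density and finite energy. He left open the case of densities in $L^p$ with large $p$, and that of solutions satisfying the energy inequality.

For constant density in dimension three, Jia and \v Sver\'ak \cite{JS} proposed to derive non-uniqueness from the spectral instability of a large self-similar solution. Albritton, Bru\'e and Colombo \cite{ABC} carried this out with an external force, using Vishik's unstable vortex \cite{Vi}. Without force there are the numerical study \cite{GS} and the computer-assisted proof announced by Hou, Wang and Yang \cite{HWY}. In dimension two, uniqueness in the energy class rules out this scenario for constant density, and more generally under \eqref{bdd}. We show that it does occur, without force, for densities in $L^p$.

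\begin{defi}\label{defweak}
A finite energy weak solution of \eqref{INS} on $[0,T]$ is a pair $(\rho,u)$ with $\rho\geq1$, $\rho-1\in L^\infty(0,T;L^1)$, $\sqrt\rho\,u\in L^\infty(0,T;L^2)$, $\na u\in L^2(0,T;L^2)$ and $\dive u=0$, such that
\begin{itemize}
\item for all $\xi,\phi\in C_c^\infty([0,T)\times\R^2)$ with $\dive\phi=0$,
\begin{gather*}
\iint\rho(\p_t\xi+u\cdot\na\xi)\,dx\,dt+\int\rho_0\,\xi(0)\,dx=0,\\
\iint\bigl\{\rho u\cdot(\p_t\phi+u\cdot\na\phi)-\na u:\na\phi\bigr\}\,dx\,dt+\int\rho_0u_0\cdot\phi(0)\,dx=0;
\end{gather*}
\item for $t\in[0,T]$,
\begin{equation}\label{energy}
\|\sqrt\rho\,u(t)\|_{L^2}^2+2\int_0^t\|\na u\|_{L^2}^2\,dt'\le\|\sqrt{\rho_0}\,u_0\|_{L^2}^2.
\end{equation}
\end{itemize}
\end{defi}

Fix $b\in(0,1)$ and write $r=|x|$. Let $\rho_0=\rho_0(r)$ be smooth for $r>0$, with
\begin{equation}\label{rho0}
\rho_0=r^{-b}\ \text{ for } r\le\tfrac12,\qquad \rho_0=1\ \text{ for } r\ge2,\qquad -b\le r\rho_0'/\rho_0\le0 .
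\end{equation}
Let $\chi(r)$ be a smooth function which equals $1$ for $r\le\frac14$ and is supported in $\{r<\frac12\}$. For $\al>0$ set
\begin{equation}\label{u0}
u_0(x)=2(2-b)\,\al\,\chi(r)\,r^{b-2}x^\perp .
\end{equation}
Then $\rho_0-1\in L^p$ for $p<2/b$, $u_0\in H^s$ for $s<b$, and $\sqrt{\rho_0}\,u_0\in L^2$. Our main result is the following.

\begin{thm}\label{thm1}
Let $b\in(0,1)$ and $N\ge1$. For every sufficiently large $\al$ there exist $T,\gamma_0>0$ and pairwise distinct finite energy weak solutions $(\rho^\gamma,u^\gamma)$, $0\le\gamma\le\gamma_0$, of \eqref{INS} on $[0,T]$, all with the data \eqref{rho0}, \eqref{u0}. Moreover:

\noindent(1) equality holds in \eqref{energy} for all $t\in[0,T]$, and $\rho^\gamma(t)$ is equimeasurable with $\rho_0$;

\noindent(2) the solution $(\rho^0,u^0)$ is radial, and $w=u^\gamma-u^0$ satisfies
\[
\|w(t)\|_{H^1}\le Ct^N,\qquad \p_tw\in L^2(0,T;L^2),\qquad w\in L^2(0,T;H^{\frac32}).
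\]
In particular, for every $p\in[1,\infty)$ and $0\le s<\min(1,2/p)$, uniqueness fails for some data with $\rho_0\ge1$, $\rho_0-1\in L^p$ and $u_0\in H^s$.
\end{thm}

\begin{rmk}
Together with \cite{HSWZ}, the theorem shows that $p=\infty$ is the only Lebesgue exponent for which finite energy solutions with $\rho_0\geq1$ are always unique. It settles both cases left open in \cite{Li} in the negative. The same solutions give non-uniqueness on $\R^2\times\mathbb T$. We do not obtain a single density that belongs to every $L^p$ with $p<\infty$.
\end{rmk}

\begin{rmk}
In the variables of \cite{HPZ}, $a_0=\rho_0^{-1}-1$ is bounded, H\"older continuous and compactly supported. Also $u_0\in\dot B^{-1+2/p}_{p,q}\cap\dot B^{-1+2/p+\e}_{p,q}$ for $1<p<2$, $q\geq1$ and $0<\e<b$. So our data meet all the hypotheses of \cite[Theorem 1.1]{HPZ} except the smallness condition. The coefficient $1+a_0$ vanishes at exactly one point.
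\end{rmk}

To explain the mechanism, put
\[
\beta=\frac1{2-b}\in\Bigl(\frac12,1\Bigr),\qquad\rho_*(x)=|x|^{-b}.
\]
Both the system \eqref{INS} and the density $\rho_*$ are invariant under
\begin{equation}\label{scaling}
(\rho,u)\longmapsto\bigl(\Lambda^{b\beta}\rho,\ \Lambda^{1-\beta}u\bigr)(\Lambda t,\Lambda^\beta x),\qquad\Lambda>0 .
\end{equation}
The energy is multiplied by $\Lambda^{1-2\beta}$, so it is supercritical for every $b>0$. For each amplitude $\al$ there is an exact self-similar solution $(\rho_*,u_*)$, given by
\begin{equation}\label{profile}
u_*=\frac\al t\,F\Bigl(\frac r{t^\beta}\Bigr)x^\perp,\qquad
F(r)=2\beta\int_0^1(1-\sigma)^{2\beta-1}e^{-\beta^2r^{2-b}\sigma}\,d\sigma .
\end{equation}
Let $w$ be a perturbation of the velocity and $\zeta$ the radial displacement of the particles. The system linearized about $(\rho_*,u_*)$ is
\begin{equation}\label{lin}
\left\{\begin{array}{l}
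\rho_*\bigl(\p_tw+u_*\cdot\na w+w\cdot\na u_*+b\,\zeta\,\dot u_*/r\bigr)-\Delta w+\na\pi=0,\\
\p_t\zeta+u_*\cdot\na\zeta=w\cdot e_r,\qquad\dive w=0,
\end{array}\right.
\end{equation}
where $\dot u_*=\p_tu_*+u_*\cdot\na u_*$. Theorem \ref{thm1} rests on the following result.

\begin{thm}\label{thm2}
Let $b\in(0,1)$. There is $c_b>0$ such that, for all large $\al$, the system \eqref{lin} has a nonzero complex solution
\[
w=t^{\lambda+\beta-1}W(x/t^\beta),\qquad\zeta=t^{\lambda+\beta}Z(x/t^\beta),\qquad\re\lambda\ge c_b\,\al,
\]
with $\sqrt{\rho_*}\,W$, $\sqrt{\rho_*}\,Z$ and $\na W$ in $L^2$.
\end{thm}

\begin{rmk}
This is the centrifugal Rayleigh-Taylor instability of a vortex with a heavy core, known in the physics literature \cite{JFC,SFMJ}. Unlike \cite{ABC}, we do not perturb an isolated inviscid eigenvalue. In the range $\al^{-\beta}\ll|x|/t^\beta\ll1$ the flow is a rigid rotation and viscosity is negligible. There the problem is invariant under dilations and has unstable \emph{continuous} spectrum. As the operator is not normal, this alone does not produce eigenvalues. We get them from the branch point of the limit of a normalized logarithmic determinant. This idea comes from the theory of large Toeplitz matrices \cite{ScSp} and of the absolute spectrum \cite{SaSc}.
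\end{rmk}

\begin{rmk}
The nonlinear step is a classical invariant cone argument. It can be run at the level of the energy, in spite of the singular density, because the density perturbation is controlled pointwise by the radial displacement; see \eqref{Theta}.
\end{rmk}

\noindent{\bf The organization of the paper.} The radial solution is constructed in Section \ref{s2}, and Theorem \ref{thm2} is proved in Section \ref{s3}. Section \ref{s4} contains the estimates for perturbations of the radial solution. Theorem \ref{thm1} is proved in Section \ref{s5}. The standard results that we use are stated in the appendix.

\medskip
\noindent{\bf Notation.} We write $x^\perp=(-x_2,x_1)$, and $(e_r,e_\theta)$ is the polar frame. An unlabelled norm $\|\cdot\|$ is the $L^2$ norm or an operator norm. The space of divergence free test fields is $C^\infty_{c,\sigma}$. We set
\[
H=\{W:\ \dive W=0,\ \sqrt{\rho_*}\,W\in L^2\},\qquad
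\cH=\{\sqrt{\rho_*}\,(W,Z)\in L^2:\ \dive W=0\},
\]
and $\|W\|_H=\|\sqrt{\rho_*}\,W\|$. Constants may depend on $b$. Except in Section \ref{s3}, they may also depend on $\al$.

\section{The radial solution}\label{s2}

Let $\rho$ be radial and independent of time, and let $u=\Omega(t,r)x^\perp$. Then $u\cdot\na\rho=0$, and $\rho u\cdot\na u=-\rho\Omega^2x$ is a gradient. So \eqref{INS} reduces to the linear equation
\begin{equation}\label{rad}
\rho\,\p_t\Omega=\Delta_4\Omega,\qquad\Delta_4=\p_r^2+\frac3r\p_r .
\end{equation}
For $\rho=\rho_*$ and $\Omega_*=t^{-1}F(r/t^\beta)$, in the variable $\xi=\beta^2r^{2-b}/t$, this is Kummer's equation
\[
\xi F_{\xi\xi}+(1+2\beta+\xi)F_\xi+F=0 .
\]
One integration by parts shows that the function in \eqref{profile} solves it. The same formula gives $F(0)=1$ and
\begin{equation}\label{Fbound}
C^{-1}\le(1+r^{2-b})F(r)\le C,\qquad |rF'(r)|\le CF(r)\min(1,r^{2-b}).
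\end{equation}
It also shows that $\Omega_*$ is smooth up to $t=0$ for $r>0$, with $\Omega_*(0,r)=2(2-b)r^{b-2}$.

\begin{prop}\label{propbase}
The system \eqref{INS} with data \eqref{rho0}, \eqref{u0} has a radial solution $(\rho_0,\bar u)$ on $(0,1]$, with $\bar u\in L^2(0,1;H^1)$ and $\bar u(t)\to u_0$ pointwise as $t\to0$. With $\dot{\bar u}=\p_t\bar u+\bar u\cdot\na\bar u$, it satisfies
\begin{gather}
t|\na\bar u|+t^2r^{-1}\bigl(|\p_t\bar u|+|\dot{\bar u}|\bigr)\le C\bigl(F(r/t^\beta)+t\bigr),\label{b1}\\
|\na(\bar u-u_*)|+t\,r^{-1}|\dot{\bar u}-\dot u_*|\le C\quad\text{for } r\le\tfrac14 .\label{b2}
\end{gather}
Moreover $|\bar u|\le C\min(t^{-1},r^{b-1})$, and $|\bar u|+|\p_t\bar u|+r^2|\na\bar u|e^{-r/2}\le Ce^{-r/2}$ for $r\geq1$.
\end{prop}

\begin{proof}
We take $\bar u=\al(\chi\Omega_*+\Omega_1)x^\perp$, where
\[
\rho_0\p_t\Omega_1-\Delta_4\Omega_1=\Sigma:=2\chi'\p_r\Omega_*+(\Delta_4\chi)\Omega_*,\qquad\Omega_1(0)=0 .
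\]
The source $\Sigma$ is smooth up to $t=0$ and supported in $\frac14\le r\le\frac12$. We solve by Duhamel's formula, using the Markov semigroup generated by $\rho_0^{-1}\Delta$ on $L^2(\R^4,\rho_0\,dx)$. As $\rho_0\ge1$, the function $\exp(Ct-\sqrt{1+r^2})$ is a supersolution. Comparison, applied to $\Omega_1$ and to $\p_t\Omega_1$, gives $|\Omega_1|+|\p_t\Omega_1|\le Ce^{-r}$. Next,
\[
r^3\p_r\Omega_1=\int_0^r(\rho_0\p_t\Omega_1-\Sigma)\,r'^3\,dr',
\]
so that $r|\p_r\Omega_1|\le C\min(r^{2-b},r^{-2})$. All the bounds follow from these and \eqref{Fbound}. In particular $\|\na\bar u(t)\|^2\le Ct^{2\beta-2}$, which is integrable because $2\beta>1$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s3}

In this section the constants do not depend on $\al$, and $(r,\theta)$ are the polar coordinates of $y=x/t^\beta$. We put $s=\log r$ and $h=rF'/F$. By \eqref{Fbound}, $h$ is bounded, and $(F,h)\to(1,0)$ as $s\to-\infty$.

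\subsection{Reduction to a scalar equation}
Let $H_2$ be the space of complex fields in $H$ whose polar components are proportional to $e^{2i\theta}$. They have the form $W=\na^\perp(r^{b/2}\varphi(s)e^{2i\theta})$, that is,
\[
(W_r,W_\theta)=r^{\frac b2-1}\bigl(-2i\varphi,\ D\varphi\bigr)e^{2i\theta},\qquad D=\p_s+\tfrac b2 .
\]
We drop the factor $2\pi$ from all integrals over $\R^2$. Then
\[
\|W\|_H^2=\int_\R\bigl(|\varphi'|^2+m^2|\varphi|^2\bigr)\,ds,\qquad m^2=4+\frac{b^2}4 .
\]
So we may identify $H_2$ with $H^1(\R)$. We have $\varphi(s)=\langle W,G_s\rangle_H$, where $G_s=G(\cdot-s)$ and $G(s)=e^{-m|s|}/(2m)$. The Cartesian components of $W$ contain only the angular frequencies $1$ and $3$, so $\|W/r\|\le\|\na W\|$. This reads
\[
\int_\R e^{-s/\beta}\bigl(|D\varphi|^2+4|\varphi|^2\bigr)\,ds\le\|\na W\|^2 .
\]
The Sobolev inequality on $[s-1,s]$ now gives
\begin{equation}\label{point}
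|\varphi(s)|^2\le C\min\bigl(\|W\|_H^2,\ e^{s/\beta}\|\na W\|^2\bigr).
\end{equation}

We look for the solution in Theorem \ref{thm2} with
\[
W\in H_2,\qquad\lambda=\al(z-2i),\qquad Z=-2i\al^{-1}r^{\frac b2-1}\eta(s)e^{2i\theta},\quad\eta\in L^2(\R).
\]
For such fields $y^\perp\cdot\na W=2iW+W^\perp$. Also
\[
\dot u_*/|x|=-t^{-2}\bigl(\al^2F^2e_r+\al F(1+\beta h)e_\theta\bigr).
\]
Hence \eqref{lin} becomes, up to a term $\rho_*^{-1}\na\pi$ in the first equation,
\begin{align}
\Bigl[z+2i(F-1)+\frac{\beta-1-\beta r\p_r}\al\Bigr]W-\frac{\Delta W}{\al\rho_*}
&=-2FW^\perp-hFW_re_\theta\notag\\
&\quad+bFZ\bigl(\al Fe_r+(1+\beta h)e_\theta\bigr),\label{e1}\\
\Bigl[z+2i(F-1)+\frac\beta\al\Bigl(2-\frac b2-\p_s\Bigr)\Bigr]\eta&=\varphi .\label{e2}
\end{align}

Consider first the evolution in $\tau=\log t$ whose generator is $-\al$ times the left side of \eqref{e1} at $z=0$. It is the Stokes flow with density $\rho_*$ in self-similar variables, perturbed by a bounded skew-adjoint term. It defines a semigroup $S_0$ on $H_2$ (see Lemma \ref{lemA1}), along which
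\[
\p_\tau\|W\|_H^2+2\|\na W\|^2=(1-2\beta)\|W\|_H^2\le0 .
\]
So for $\re z>0$ the left side of \eqref{e1} has the inverse $\cR(z)=\al\int_0^\infty e^{-\al z\tau}S_0(\tau)\,d\tau$. By the Cauchy-Schwarz inequality in $\tau$,
\begin{equation}\label{Rbound}
\|\cR(z)U\|_H\le\frac{\|U\|_H}{\re z},\qquad\|\na\cR(z)U\|^2\le\frac{\al\|U\|_H^2}{\re z}.
\end{equation}

Fix $c>0$. From now on $\re z\ge c$ and $\al$ is large. Equation \eqref{e2} has a unique solution $\eta\in L^2$, and $F\eta=Q(z)(F\varphi)$, where
\[
Q(z)=\Bigl[z+2i(F-1)+\frac\beta\al\Bigl(2-\frac b2+h-\p_s\Bigr)\Bigr]^{-1},\qquad\|Q(z)\|_{L^2\to L^2}\le\frac2{\re z}.
\]

We now pair the right side of \eqref{e1} with the element $\widetilde W$ of $H_2$ that corresponds to $\phi\in H^1(\R)$. The first term gives
\[
\langle-2FW^\perp,\widetilde W\rangle_H=4i\int F\bigl((\varphi\bar\phi)'+b\varphi\bar\phi\bigr)\,ds=4i\int(b-h)F\varphi\,\bar\phi\,ds .
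\]
So the whole right side depends only on $g=F\varphi$. It equals $\Gamma(z)g$, where the uniformly bounded operator $\Gamma(z):L^2(\R)\to H_2$ is defined by
\begin{equation}\label{Gamma}
\begin{split}
\langle\Gamma g,\widetilde W\rangle_H={}&\int\bigl(4i(b-h)g+4bF\,Qg\bigr)\bar\phi\,ds\\
&+\int\Bigl(2ihg-\frac{2ib}\al(1+\beta h)Qg\Bigr)\overline{D\phi}\,ds .
\end{split}
\end{equation}
Define $\cK_\al(z)$ on $L^2(\R)$ by
\[
(\cK_\al(z)g)(s)=F(e^s)\,\langle\cR(z)\Gamma(z)g,G_s\rangle_H .
\]
If $g=\cK_\al(z)g$ with $g\ne0$, then $W=\cR\Gamma g$ satisfies $F\varphi=g$ and $\na W\in L^2$. It therefore gives a nonzero solution of \eqref{e1}, \eqref{e2}. It remains to find $z$, with real part bounded below, for which $1$ is an eigenvalue of $\cK_\al(z)$.

\subsection{The estimate of the kernel}
Let $L=\beta\log\al$ and $I=(-L,0)$. Let $\mathcal G$ be the operator $g\mapsto1_I\,(G*g)$, and put
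\[
\mu(z)=\frac{4ib}z+\frac{4b}{z^2}.
\]

\begin{lem}\label{lemK}
The operator $\cK_\al(z)$ is analytic in $\{\re z>c\}$, with
\[
\|\cK_\al(z)\|\le\frac C{\re z},\qquad\|\cK_\al(z)\|_{HS}^2\le CL .
\]
For each fixed $z$ we have $\|\cK_\al(z)-\mu(z)\mathcal G\|_{HS}^2=o(L)$ as $\al\to\infty$.
\end{lem}

\begin{proof}
Analyticity and the first bound are clear. Write $(\cK_\al g)(s)=\langle g,k_s\rangle_{L^2}$, where $k_s=F(e^s)\Gamma^*\cR^*G_s$. By \eqref{point} and \eqref{Rbound},
\begin{equation}\label{ks}
\|k_s\|^2\le CF(e^s)^2\min\bigl(1,\al e^{s/\beta}\bigr).
\end{equation}
The right side is bounded, and its integral over $\R\setminus I$ is $O(1)$. This proves the second bound.

For the last assertion, let $\al\to\infty$ and choose $s_\al$ with $s_\al\to-\infty$ and $s_\al+L\to+\infty$. Translate all functions of $s$ by $s_\al$. This is a unitary operation on $L^2$ and on $H_2$. After translation, $F\to1$ and $h\to0$ locally uniformly. The coefficient of the viscous term in \eqref{e1} is $\al^{-1}\rho_*^{-1}r^{-2}=e^{-(s+s_\al+L)/\beta}$, and it tends to $0$ locally uniformly as well.

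Hence, for $\phi\in C_c^\infty(\R)$, the formal adjoint of the left side of \eqref{e1} maps $\widetilde W$ to $\bar z\widetilde W+o(1)$ in $H_2$. Apply $\cR^*$, which is uniformly bounded. By density, $\cR^*\to\bar z^{-1}$ strongly on $H_2$. In the same way $Q^*\to\bar z^{-1}$ strongly on $L^2$. Then \eqref{Gamma} shows that $\Gamma^*$ tends strongly to the map $\widetilde W\mapsto\overline{z\mu(z)}\,\phi$. We conclude that
\[
\|k_{s_\al}-\overline{\mu(z)}\,G_{s_\al}\|\to0 .
\]
The sequence $s_\al$ was arbitrary. So $\|k_s-\overline{\mu(z)}G_s\|$ is uniformly small when $s\in I$ is far from both ends of $I$ and $\al$ is large. Together with \eqref{ks}, this gives $\int\|k_s-1_I(s)\overline{\mu(z)}G_s\|^2\,ds=o(L)$.
\end{proof}

\subsection{The zeros of the determinant}
The function $m^2-\mu(z)$ has a simple zero at
\[
z_0=\frac{2ib+2\sqrt{b(m^2-b)}}{m^2}.
\]
We take $c=c_b=\frac12\re z_0>0$ and set $d_\al(z)=\det_2(1-\cK_\al(z))$. By Lemma \ref{lemA2}, Theorem \ref{thm2} will follow once we show that $d_\al$ vanishes somewhere in $\{\re z>c\}$ for all large $\al$.

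Suppose that this fails along a sequence $\al\to\infty$. Then $\Phi_\al=L^{-1}\log d_\al$ is analytic in the whole half-plane. By Lemmas \ref{lemK} and \ref{lemA2}, $\re\Phi_\al\le C$ there. For $\re z$ large we have $\|\cK_\al\|\le\frac12$, and we choose the branch for which
\[
\Phi_\al(z)=-\sum_{k\ge2}\frac{\tr\cK_\al(z)^k}{kL}.
\]
The $k$-th term is $O(2^{-k})$, uniformly in $\al$. For fixed $k\geq2$, Lemma \ref{lemK} gives $\tr\cK_\al^k=\mu^k\tr\mathcal G^k+o(L)$. By dominated convergence,
\[
\frac{\tr\mathcal G^k}L=\frac1L\int_{I^k}G(s_1-s_2)\cdots G(s_k-s_1)\,ds_1\cdots ds_k\longrightarrow\frac1{2\pi}\int_\R\frac{d\xi}{(\xi^2+m^2)^k}.
\]
Therefore, for $\re z$ large,
\begin{align*}
\Phi_\al(z)\longrightarrow{}&\frac1{2\pi}\int_\R\Bigl[\log\Bigl(1-\frac{\mu(z)}{\xi^2+m^2}\Bigr)+\frac{\mu(z)}{\xi^2+m^2}\Bigr]d\xi\\
&=\sqrt{m^2-\mu(z)}-m+\frac{\mu(z)}{2m}.
\end{align*}
The real parts of the $\Phi_\al$ are bounded above, and $\Phi_\al$ converges at some points. By Montel's theorem, a subsequence converges on $\{\re z>c\}$ to an analytic function $\Phi$. By analytic continuation,
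\[
\Bigl(\Phi+m-\frac\mu{2m}\Bigr)^2=m^2-\mu\quad\text{on }\{\re z>c\}.
\]
The left side has only zeros of even order, while the right side has the simple zero $z_0$. This contradiction proves Theorem \ref{thm2}. \qed

\section{The estimates of the perturbation}\label{s4}

\subsection{The energy estimate}
Let $t_0\in(0,1)$ and $M\ge2$, and put $\bar\rho=\min(\rho_0,M)$. Let $R_0\ge r/2$ be a Lipschitz function that equals $r$ outside a compact set. Let $w_0\in H^1$ be divergence free. Theorem \ref{thmA1} provides a solution $(\rho,u)$ for $t\ge t_0$, with density $\bar\rho(R_0)$ and velocity $\bar u(t_0)+w_0$ at time $t_0$. We call it an \emph{approximate solution}.

Let $R$ solve $\p_tR+u\cdot\na R=0$ with $R(t_0)=R_0$. Then $\rho=\bar\rho(R)$, and
\begin{equation}\label{rearr}
|\{R(t)<a\}|\le4\pi a^2\quad\text{for all }a>0 .
\end{equation}
Set $w=u-\bar u$ and $\zeta=r-R$. By \eqref{rho0}, the ratio $\bar\rho(r)/\bar\rho(R)$ lies between $1$ and $(R/r)^b$. Since $b<1$, it lies between $1$ and $R/r$. Therefore
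\begin{equation}\label{Theta}
\rho-\bar\rho(r)=\rho\,\Theta\,\frac\zeta r,\qquad\Theta=\frac{1-\bar\rho(r)/\bar\rho(R)}{1-R/r}\in[0,1],
\end{equation}
where we put $\Theta=b$ on $\{\zeta=0\}$. Subtracting the equation of $\bar u$, we obtain
\begin{equation}\label{pert}
\left\{\begin{array}{l}
\rho\bigl(\p_tw+u\cdot\na w+w\cdot\na\bar u+\Theta\,\zeta\,\dot{\bar u}/r\bigr)-\Delta w+\na\pi=f,\\
\p_t\zeta+u\cdot\na\zeta=w\cdot e_r,\qquad\dive w=0,
\end{array}\right.
\end{equation}
with $f=(\rho_0-\bar\rho)\p_t\bar u$. By \eqref{b1},
\begin{equation}\label{fsmall}
\sup_{t_0\le t\le1}\|f(t)\|\to0\quad\text{as }M\to\infty,\text{ for fixed }t_0 .
\end{equation}

As functions of $y=x/t^\beta$, we define
\[
\varrho=t^{b\beta}\rho,\qquad W=t^{1-\beta}w,\qquad Z=t^{-\beta}\zeta,\qquad v=\sqrt\varrho\,(W,Z).
\]
Thus $\|v(t)\|^2=t^{1-2\beta}E(t)$, where $E=\int\rho(|w|^2+t^{-2}\zeta^2)\,dx$.

\begin{lem}\label{lemE}
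There is a constant $C_*$ such that every approximate solution satisfies, for $t\le1$,
\begin{equation}\label{E1}
t\frac d{dt}\|v\|^2+2\|\na W\|^2\le\frac54\|v\|^2+C_*\int(F+t)\varrho|W|^2\,dy+4\|f\|^2 .
\end{equation}
\end{lem}

\begin{proof}
Multiply the equations in \eqref{pert} by $w$ and by $t^{-2}\rho\zeta$. With $\omega=F(r/t^\beta)+t$, the bounds \eqref{b1} and \eqref{Theta} give
\[
\frac12E'+\|\na w\|^2+\int\frac{\rho\zeta^2}{t^3}\le\int\rho\Bigl(\frac{C\omega}t|w|^2+\frac{1+C\omega}{t^2}|\zeta||w|\Bigr)+\|f\|E^{\frac12}.
\]
By Young's inequality, and since $\omega\le2$,
\[
\frac12E'+\|\na w\|^2\le\frac1t\int\rho\Bigl(\frac12+C\omega\Bigr)|w|^2+\frac E{8t}+2t\|f\|^2 .
\]
Multiplying by $2t^{2-2\beta}$ and using $\frac12<\beta<1$, we get \eqref{E1}.
\end{proof}

Although $C_*$ is large, the term that it multiplies is compact. Fix a sequence $(\phi_i)\subset C^\infty_{c,\sigma}$ which is dense in $H$.

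\begin{lem}\label{lemEhr}
There is an integer $K$ with the following property. If $\varrho\geq0$ and $\|\varrho-\rho_*\|_{L^2(B_K)}\le1/K$, then every divergence free $W\in H^1_{\rm loc}$ with $\sqrt\varrho\,W\in L^2$ satisfies
\[
C_*\int F\varrho|W|^2\le\|\na W\|^2+\frac14\int\varrho|W|^2+K\sum_{i\le K}\Bigl|\int\varrho W\cdot\phi_i\Bigr|^2 .
\]
\end{lem}

\begin{proof}
Otherwise there is a counterexample $(\varrho_K,W_K)$ for each $K$, and we may assume that the left side equals $1$. Then $\varrho_K\to\rho_*$ in $L^2_{\rm loc}$, and $\na W_K$ and $\sqrt{\varrho_K}W_K$ are bounded in $L^2$. So $W_K$ is bounded in $H^1_{\rm loc}$, and a subsequence converges in $L^4_{\rm loc}$ to some $W\in H$. This limit is orthogonal to every $\phi_i$, hence it is zero. Since $F\to0$ at infinity, we get $\int F\varrho_K|W_K|^2\to0$, a contradiction.
\end{proof}

Consequently, whenever $C_*t\le\frac12$ and $\|\varrho(t)-\rho_*\|_{L^2(B_K)}\le1/K$,
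\begin{equation}\label{E2}
t\frac d{dt}\|v\|^2\le2\|v\|^2+K\sum_{i\le K}\Bigl|\int\varrho W\cdot\phi_i\Bigr|^2+4\|f\|^2 .
\end{equation}

\subsection{The estimate of the linearized flow}
For a solution of \eqref{lin}, define $v$ as above with $\varrho=\r_{}\!\!\rho_*$ replaced simply by $\rho_*$. By Lemma \ref{lemA1} and the invariance \eqref{scaling}, $v(e^\tau)=S(\tau)v(1)$ for a semigroup $S$ on $\cH$. The proof of \eqref{E2} applies, with $f=0$ and for all $t\ge1$. It gives
\[
\|S(\tau)v\|^2\le e^{2\tau}\|v\|^2+K\int_0^\tau e^{2(\tau-\tau')}\sum_{i\le K}\bigl|\langle S(\tau')v,\sqrt{\rho_*}(\phi_i,0)\rangle\bigr|^2\,d\tau' .
\]
The integral tends to zero along every weakly null sequence in $\cH$. So the essential norm of $S(1)$ is at most $e$. Outside the closed disc of radius $e$, the spectrum of $S(1)$ consists of isolated eigenvalues of finite multiplicity.

Fix $\sigma\ge1$, and take $\al$ so large that Theorem \ref{thm2} applies and $c_b\al>\sigma+1$. Choose $\sigma<\sigma_1<\sigma_2<\sigma+1$ so that $S(1)$ has no spectrum in $\{e^{\sigma_1}\le|z|\le e^{\sigma_2}\}$. Let $P$ be the spectral projection for $\{|z|>e^{\sigma_2}\}$. It is real, has finite rank and commutes with $S(\tau)$. By Theorem \ref{thm2}, $P\ne0$. For $0\le\tau'\le\tau$ we have
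\begin{equation}\label{dich}
\|S(\tau)(1-P)\|\le Ce^{\sigma_1\tau},\qquad\|PS(\tau')v\|\le Ce^{-\sigma_2(\tau-\tau')}\|PS(\tau)v\| .
\end{equation}
We extend $P$ to $L^2(\R^2;\R^3)$ by setting $P=0$ on $\cH^\perp$.

\subsection{An invariant cone}

\begin{prop}\label{propcone}
There exist $C_1\ge2$, $\ell>0$ and $\delta\in(0,e^{-\ell})$ with the following property. Suppose that an approximate solution satisfies, at some time $t\in[t_0,\delta]$,
\[
Mt^{b\beta}\ge\frac1\delta,\qquad0<\|v(t)\|\le\min\bigl(\delta,C_1\|Pv(t)\|\bigr),\qquad\sup_{[t,e^\ell t]}\|f\|\le\delta\|v(t)\| .
\]
Then
\[
\|v(e^\ell t)\|\le C_1\|Pv(e^\ell t)\|\quad\text{and}\quad\|Pv(e^\ell t)\|\ge e^{\sigma\ell}\|Pv(t)\| .
\]
\end{prop}

\begin{proof}
The constants $C_1$ and $\ell$ are chosen in Step 3. Suppose that no $\delta$ works. Then there is a sequence of counterexamples, at times $t_j$, with $\delta=\delta_j\to0$. Put $\e_j=\|v_j(t_j)\|$. Use \eqref{scaling} to move $t_j$ to $1$, and rescale $R_j$ and $\zeta_j$ as lengths. This does not change $v_j$, and it multiplies the $L^2$ norm of $f_j$ by $t_j$. We now work on $[1,e^\ell]$. By \eqref{E1} and Gronwall's inequality, $v_j/\e_j$ is bounded in $L^\infty_tL^2$, and $\na w_j/\e_j$ is bounded in $L^2_tL^2$.

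\smallskip\noindent{\it Step 1. Convergence of the coefficients.} On every compact subset of $[0,\infty)$ and for large $j$, the rescaled profile $\bar\rho_j(R)$ equals $\min(R^{-b},M_jt_j^{b\beta})$, where $M_jt_j^{b\beta}\to\infty$. Everywhere,
\[
\min(R^{-b},1)\le\bar\rho_j(R)\le2\max(R^{-b},1).
\]
Since $\int\rho_j|R_j-r|^2\le C\e_j^2\to0$, the lower bound gives $R_j\to r$ locally in measure, uniformly in time. Hence $\Theta_j\to b$ and $\rho_j\to\rho_*$ in the same sense. By the upper bound and \eqref{rearr}, $\rho_j$ is bounded in $L^q_{\rm loc}$ for every $q<2/b$. As $2/b>2$, it follows that $\rho_j\to\rho_*$ in $L^\infty_tL^2_{\rm loc}$. By \eqref{b2}, the rescaled fields $\bar u_j$, $\na\bar u_j$ and $\dot{\bar u}_j/r$ converge locally uniformly to those of $u_*$.

\smallskip\noindent{\it Step 2. The limit is linear.} For $\phi\in C^\infty_{c,\sigma}$ and $\xi\in C_c^\infty$, the system \eqref{pert} gives
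\begin{align*}
\frac d{dt}\int\rho_jw_j\cdot\phi={}&\int\rho_jw_j\cdot(u_j\cdot\na\phi)-\int\na w_j:\na\phi+\int f_j\cdot\phi\\
&-\int\rho_j\bigl(w_j\cdot\na\bar u_j+\Theta_j\zeta_j\dot{\bar u}_j/r\bigr)\cdot\phi,\\
\frac d{dt}\int\rho_j\zeta_j\xi={}&\int\rho_j\zeta_j\,u_j\cdot\na\xi+\int\rho_j(w_j\cdot e_r)\,\xi .
\end{align*}
Replacing $u_j$ by $\bar u_j$ makes an error $O(\e_j^2)$, and the term with $f_j$ is $o(\e_j)$. Divide by $\e_j$. The pairings on the left are then equicontinuous in time. Every remaining term on the right is the product of a strongly convergent and a weakly convergent factor in $L^2$. So, along a subsequence, $\sqrt{\rho_j}(w_j,\zeta_j)/\e_j$ converges weakly to $\sqrt{\rho_*}(w,\zeta)$, where $(w,\zeta)$ solves \eqref{lin} in the class of Lemma \ref{lemA1}.

Thus there is $v_\infty\in\cH$ such that, for every $\tau\in[0,\ell]$, the orthogonal projection of $v_j(e^\tau)/\e_j$ on $\cH$ converges weakly to $S(\tau)v_\infty$. In particular
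\[
\e_j^{-1}Pv_j(e^\tau)\to PS(\tau)v_\infty,\qquad\|v_\infty\|\le1,\qquad\|Pv_\infty\|\ge1/C_1 .
\]

\smallskip\noindent{\it Step 3. Conclusion.} Let $A=\|PS(\ell)v_\infty\|$. By Step 1, the inequality \eqref{E2} holds on the whole interval for large $j$. By Step 2 and \eqref{dich},
\begin{align*}
\limsup_j\frac{\|v_j(e^\ell)\|^2}{\e_j^2}&\le e^{2\ell}+C\int_0^\ell e^{2(\ell-\tau)}\bigl(e^{2\sigma_1\tau}+e^{-2\sigma_2(\ell-\tau)}A^2\bigr)\,d\tau\\
&\le C_0^2\bigl(e^{\sigma_1\ell}+A\bigr)^2 .
\end{align*}
Since $\sigma_2>\sigma_1>1$, the constant $C_0\ge1$ does not depend on $\ell$ or $C_1$. Take $C_1=2C_0$. By \eqref{dich}, $A\ge C^{-1}e^{\sigma_2\ell}\|Pv_\infty\|$. Take $\ell$ so large that $C^{-1}e^{\sigma_2\ell}\ge2C_1e^{\sigma_1\ell}$. Then $A\ge2e^{\sigma_1\ell}$, and so
\[
\limsup_j\frac{\|v_j(e^\ell)\|}{\e_j}\le\frac34C_1A,\qquad A\ge2e^{\sigma\ell}\|Pv_\infty\|>0 .
\]
Both conclusions of the proposition hold for large $j$, which is a contradiction.
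\end{proof}

\subsection{The $H^1$ estimate}

\begin{prop}\label{propH1}
There is $\kappa>4$, depending only on $b$, such that every approximate solution satisfies
\[
\frac d{dt}\|\na w\|^2+C^{-1}\bigl(\|\p_tw\|^2+\|w\|_{H^{3/2}}^2\bigr)\le Ct^{-\kappa}\bigl(\|\na w\|^2+E\bigr)+C\|f\|^2
\]
as long as $t\le1$ and $\|w\|_{H^1}\le1$. The constant $C$ does not depend on $M$ or $t_0$.
\end{prop}

\begin{proof}
Fix $q\in(2,2/b)$. By \eqref{rearr}, $\rho$ is uniformly bounded in $L^q+L^\infty$. So multiplication by $\sqrt\rho$ maps $H^{1/q}$ to $L^2$, and $L^2$ to $H^{-1/q}$. Put
\[
X=\|w\|_{H^{2-1/q}},\qquad Y=\|\sqrt\rho\,u\cdot\na w\|+t^{-1}E^{\frac12}+\|f\| .
\]
We multiply \eqref{pert} by $\p_tw$, and we also regard \eqref{pert} as a steady Stokes system. Using \eqref{b1} and $\rho\ge1$, we get
\[
\frac d{dt}\|\na w\|^2+\|\sqrt\rho\,\p_tw\|^2\le CY^2,\qquad X\le C\bigl(\|\sqrt\rho\,\p_tw\|+Y\bigr).
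\]
Now $|\bar u|\le C/t$, $H^{3/2}\subset W^{1,4}$, and $H^1\subset L^p$ for $2\le p<\infty$. Since $q>2$, H\"older's inequality and interpolation give
\[
\|\sqrt\rho\,u\cdot\na w\|\le C\bigl(t^{-1}+\|w\|_{H^1}\bigr)\|w\|_{H^{3/2}}\le Ct^{-1}\|w\|_{H^1}^\vartheta X^{1-\vartheta},
\]
with $\vartheta=\frac{q-2}{2q-2}\in(0,\frac12)$. Young's inequality finishes the proof, with $\kappa=2/\vartheta$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s5}

Set $\sigma=N+\kappa$, and take $\al$ large as in Section \ref{s4}. With $C_1,\ell,\delta$ from Proposition \ref{propcone}, let $T=\delta$ and $t_k=e^{-k\ell}T$. The solution $(\rho^0,u^0)$ is $(\rho_0,\bar u)$. We now construct $(\rho^\gamma,u^\gamma)$ for small $\gamma>0$.

\subsection{The choice of the approximate solutions}
Since $P\ne0$, we can find by density real $W_0\in C^\infty_{c,\sigma}$ and $Z_0\in C_c^\infty(\R^2\setminus\{0\})$ such that $v_0=\sqrt{\rho_*}(W_0,Z_0)$ satisfies $\|v_0\|=1$ and $\|Pv_0\|>\frac34$. Consider the approximate solution that starts at time $t_n$, with
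\[
w=\e\,t_n^{\beta-1}W_0(x/t_n^\beta),\qquad R=r-\e\,t_n^\beta Z_0(x/t_n^\beta).
\]
By dominated convergence, $v(t_n)/\e\to v_0$ in $L^2$ as $\e\to0$, $t_n\to0$ and $Mt_n^{b\beta}\to\infty$. So there is $\e_0\in(0,\delta)$ such that, if $\e\le\e_0$, $t_n\le\e_0$ and $Mt_n^{b\beta}\ge1/\e_0$, then $R(t_n)\ge r/2$ and
\begin{equation}\label{start}
\|Pv(t_n)\|\ge\e/2,\qquad\|v(t_n)\|\le2\|Pv(t_n)\| .
\end{equation}

Let $0<\gamma<\min(\e_0/2,\delta/C_1)$, and let $n$ be large. By \eqref{E1} and Gronwall's inequality,
\[
\max_{0\le k\le n}\|Pv(t_k)\|\le C_n\Bigl(\e+\sup_{[t_n,1]}\|f\|\Bigr),
\]
where $C_n\geq1$ does not depend on $\e$ or $M$. Put $\e_n=\gamma/(4C_n)$. By \eqref{fsmall}, we can choose $M=M_n$ so that
\begin{equation}\label{Mn}
M_nt_n^{b\beta}\ge\max\Bigl(n,\frac1{\e_0}\Bigr),\qquad\sup_{[t_n,1]}\|f\|\le\frac{\delta\,\e_n}{2\|P\|}.
\end{equation}
By Theorem \ref{thmA1}, the maximum above is a continuous function of $\e$. It is less than $\gamma$ at $\e=\e_n$, and by \eqref{start} it is larger than $\gamma$ at $\e=\e_0$. We fix $\e\in(\e_n,\e_0)$ for which it equals $\gamma$, and we denote the corresponding solution by $(\rho_n,u_n)$.

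We apply Proposition \ref{propcone} successively at $t_n,t_{n-1},\dots,t_1$. Its hypotheses hold at each step by induction. Indeed, the cone condition gives $\|v(t_k)\|\le C_1\gamma\le\delta$. Also $\|Pv(t_k)\|\ge\e_n/2$, so \eqref{Mn} gives the required bound on $f$. Thus $\|Pv(t_k)\|$ grows by at least the factor $e^{\sigma\ell}$ at each step, and its maximum is attained at $k=0$. We obtain
\begin{equation}\label{key}
\|Pv_n(T)\|=\gamma,\qquad\|v_n(t_k)\|\le C_1\gamma\,(t_k/T)^\sigma\quad(0\le k\le n).
\end{equation}
From now on the constants may depend on $T$, but not on $n$ or $\gamma$. By \eqref{start}, \eqref{Mn} and \eqref{key}, both $\e$ and $\sup\|f\|$ are at most $C\gamma t_n^\sigma$. We use \eqref{E1} on each interval $[t_k,t_{k-1}]$ and sum in $k$. This gives
\[
E_n(t)+\int_{t_n}^t\|\na w_n\|^2\,dt'\le C\gamma^2t^{2\sigma},\qquad t_n\le t\le T .
\]
Moreover $\|\na w_n(t_n)\|^2\le C\gamma^2t_n^{2\sigma-1}$. Proposition \ref{propH1}, integrated over the same intervals, yields
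\begin{equation}\label{H1}
\|w_n(t)\|_{H^1}^2+\int_{t_n}^t\bigl(\|\p_tw_n\|^2+\|w_n\|_{H^{3/2}}^2\bigr)\,dt'\le C\gamma^2t^{2\sigma-\kappa}\le C\gamma^2t^{2N}
\end{equation}
as long as $\|w_n\|_{H^1}\le1$. If $\gamma\le\gamma_0$ with $\gamma_0$ small enough, a continuity argument shows that \eqref{H1} holds on all of $[t_n,T]$.

\subsection{Passage to the limit}
For $t<t_n$, put $u_n=\bar u$ and transport $R_n$ by $\bar u$. Then $|R_n(0)-r|\le Ct_n^\beta$. By \eqref{H1} and the Aubin-Lions lemma, along a subsequence $w_n\to w$ in $C([t,T];L^4_{\rm loc})$ for every $t>0$. The limit satisfies the bounds in part (2) of the theorem. Put $u=\bar u+w$.

We apply Theorem \ref{thmA2} to $(a-R_n)_+$, for each $a>0$. It shows that $R_n\to R$ locally in measure, uniformly in time. Here $R$ is the unique renormalized solution of
\[
\p_tR+u\cdot\na R=0,\qquad R(0)=r,
\]
and $R(t)$ is equimeasurable with $r$. By \eqref{rearr}, $\rho_n\to\rho:=\rho_0(R)$ in $C([0,T];L^2_{\rm loc})$. So $(\rho,u)$ solves \eqref{INS} for $t>0$, and $\rho(t)$ is equimeasurable with $\rho_0$. As $t\to0$, we have $\rho(t)\to\rho_0$ in $L^2_{\rm loc}$ and $u(t)\to u_0$ in $L^2$. Thus the weak formulation in Definition \ref{defweak} holds.

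Each $(\rho_n,u_n)$ satisfies the energy equality from time $t_n$. We have $\rho_n(t_n)\le2\rho_0$ and $\|w_n(t_n)\|_{H^1}\to0$. By Proposition \ref{propbase} and dominated convergence, the energy at time $t_n$ tends to $\|\sqrt{\rho_0}\,u_0\|^2$. Hence \eqref{energy} holds for $(\rho,u)$. Together with Fatou's lemma, this also gives
\begin{equation}\label{cont0}
\|\sqrt\rho\,u(t)\|\to\|\sqrt{\rho_0}\,u_0\|\quad\text{as }t\to0 .
\end{equation}

Let $0<t'<t\le T$. On $[t',t]$ we have $u\in L^\infty H^1$ and $\p_tu\in L^2L^2$. Since $\rho\in L^\infty(L^q+L^\infty)$ with $q>2$, both $\rho u$ and $\rho u\otimes u$ belong to $L^\infty L^2$. By density, we may therefore test the momentum equation with $u$, and the continuity equation with $|u|^2/2$. The difference of the two identities is the energy equality on $[t',t]$. Letting $t'\to0$ and using \eqref{cont0}, we obtain part (1). The same argument applies to $(\rho_0,\bar u)$.

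\subsection{The solutions are distinct}
Denote the solution just constructed by $(\rho^\gamma,u^\gamma)$, and define $v^\gamma$ from $(\rho^\gamma,u^\gamma,R)$ as in Section \ref{s4}. The sequence $v_n(T)$ is bounded in $L^2$ and converges locally in measure to $v^\gamma(T)$. So it converges weakly. Since $P$ has finite rank, \eqref{key} gives
\[
\|Pv^\gamma(T)\|=\gamma .
\]
This is also true for $\gamma=0$. The velocity $u^\gamma$ determines $R$, hence $\rho^\gamma$ and $v^\gamma$. Therefore different values of $\gamma$ give different velocities.

For the last assertion of the theorem, choose $b$ with $s<b<\min(1,2/p)$. The proof of Theorem \ref{thm1} is complete. \qed

\appendix
\section{Some standard facts}

\begin{lem}\label{lemA1}
The space $C^\infty_{c,\sigma}$ is dense in $H$ and in $V=\{w\in H:\na w\in L^2\}$. For data at $t=1$ with $\sqrt{\rho_*}(w,\zeta)\in\cH$, and for every $T>1$, the system \eqref{lin} has a unique weak solution with
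\[
w\in L^\infty(1,T;H)\cap L^2(1,T;V),\qquad\sqrt{\rho_*}\,\zeta\in L^\infty(1,T;L^2).
\]
It is continuous in time and satisfies the energy identity. The same holds for the Stokes system $\rho_*\p_tw-\Delta w+\na\pi=0$ with bounded zero order perturbations.
\end{lem}

\begin{proof}
Write $w=\na^\perp\psi$. Subtract from $\psi$ its mean over the annulus $\{a<r<2a\}$, and cut off in this annulus. By Poincar\'e's inequality and $b<2$, the error tends to zero as $a\to\infty$, in the norm of $H$ or of $V$. Then mollify, which is allowed because $\rho_*$ is an $A_2$ weight.

For $t\ge1$ the functions $\sqrt{\rho_*}\,u_*$, $\na u_*$ and $\dot u_*/r$ are bounded. The flow of $u_*$ rotates each circle about the origin, so it preserves $\rho_*$, and $\zeta$ is obtained from $w$ by integration along it. The result now follows from J.-L. Lions' theorem for parabolic equations in $V\subset H\subset V'$, together with a contraction argument on short time intervals.
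\end{proof}

\begin{lem}[{\cite[Chapter 9]{Simon}}]\label{lemA2}
The regularized determinant $\det_2(1-\cK)$ is an analytic function of the Hilbert-Schmidt operator $\cK$. It vanishes if and only if $1$ is an eigenvalue of $\cK$. It satisfies $|\det_2(1-\cK)|\le\exp(C\|\cK\|_{HS}^2)$. If $\|\cK\|<1$, it equals $\exp(-\sum_{k\ge2}k^{-1}\tr\cK^k)$.
\end{lem}

\begin{thm}[\cite{PZZ}]\label{thmA1}
Suppose that the initial density is bounded from above and below by positive constants, and that the initial velocity is divergence free and belongs to $H^1(\R^2)$. Then \eqref{INS} has a unique global solution such that, on bounded time intervals, $u\in L^\infty H^1\cap L^2H^2$, $\p_tu\in L^2L^2$ and $\na u\in L^1L^\infty$. Lipschitz densities remain Lipschitz. For uniformly Lipschitz densities with uniform positive bounds, and velocities bounded in $H^1$, the solution depends continuously on the data in the $L^4\times L^2$ distance.
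\end{thm}

The last two statements follow from the bound on $\na u$. Indeed, if $(\delta\rho,\delta u)$ is the difference of two such solutions and $\dot u=\p_tu+u\cdot\na u$, then
\begin{gather*}
\frac d{dt}\|\delta\rho\|_{L^4}\le C\|\delta u\|_{L^4},\\
\frac d{dt}\|\sqrt\rho\,\delta u\|^2+\|\na\delta u\|^2\le C\|\na u\|_{L^\infty}\|\delta u\|^2+C\|\dot u\|\,\|\delta\rho\|_{L^4}\|\delta u\|_{L^4},
\end{gather*}
and Gronwall's inequality applies. The flow maps, and hence the functions $R$, then depend continuously on the data too.

\begin{thm}[\cite{DL}]\label{thmA2}
Let $u\in L^2(0,T;H^1)$ be divergence free. For data in $L^1\cap L^\infty$, the equation $\p_tg+u\cdot\na g=0$ has a unique solution in $L^\infty(0,T;L^1\cap L^\infty)$. It is renormalized and equimeasurable with its data. Suppose that divergence free fields $u_n$, bounded in $L^2(0,T;H^1)$, converge to $u$ in $L^1_{\rm loc}([0,T]\times\R^2)$. Suppose also that the data converge in $L^1$ and stay bounded in $L^\infty$. Then the solutions converge in $C([0,T];L^1_{\rm loc})$.
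\end{thm}

\begin{thebibliography}{99}
\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, Non-uniqueness of Leray solutions of the forced Navier-Stokes equations, {\it Ann. of Math.} {\bf 196} (2022), 415--455.
\bibitem{DM1} R. Danchin and P. B. Mucha, Incompressible flows with piecewise constant density, {\it Arch. Ration. Mech. Anal.} {\bf 207} (2013), 991--1023.
\bibitem{DM2} R. Danchin and P. B. Mucha, The incompressible Navier-Stokes equations in vacuum, {\it Comm. Pure Appl. Math.} {\bf 72} (2019), 1351--1385.
\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, {\it Invent. Math.} {\bf 98} (1989), 511--547.
\bibitem{GS} J. Guillod and V. \v Sver\'ak, Numerical investigations of non-uniqueness for the Navier-Stokes initial value problem in borderline spaces, arXiv:1704.00560.
\bibitem{HSWZ} T. Hao, F. Shao, D. Wei and Z. Zhang, Global well-posedness of inhomogeneous Navier-Stokes equations with bounded density, arXiv:2406.19907.
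\bibitem{HWY} T. Hou, Y. Wang and C. Yang, Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation, preprint (2025).
\bibitem{HPZ} J. Huang, M. Paicu and P. Zhang, Global well-posedness of incompressible inhomogeneous fluid systems with bounded density or non-Lipschitz velocity, {\it Arch. Ration. Mech. Anal.} {\bf 209} (2013), 631--682.
\bibitem{JS} H. Jia and V. \v Sver\'ak, Are the incompressible 3d Navier-Stokes equations locally ill-posed in the natural energy space?, {\it J. Funct. Anal.} {\bf 268} (2015), 3734--3766.
\bibitem{JFC} L. Joly, J. Fontane and P. Chassaing, The Rayleigh-Taylor instability of two-dimensional high-density vortices, {\it J. Fluid Mech.} {\bf 537} (2005), 415--431.
\bibitem{Ka} A. V. Kazhikhov, Solvability of the initial-boundary value problem for the equations of the motion of an inhomogeneous viscous incompressible fluid, {\it Dokl. Akad. Nauk SSSR} {\bf 216} (1974), 1008--1010.
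\bibitem{LS} O. A. Lady\v zenskaja and V. A. Solonnikov, Unique solvability of an initial- and boundary-value problem for viscous incompressible nonhomogeneous fluids, {\it J. Soviet Math.} {\bf 9} (1978), 697--749.
\bibitem{Li} X. Li, Space-time localized nonuniqueness for the inhomogeneous Navier-Stokes equations, arXiv:2610.28130.
\bibitem{Lions} P.-L. Lions, {\it Mathematical Topics in Fluid Mechanics, Vol. 1}, Oxford University Press, 1996.
\bibitem{PZZ} M. Paicu, P. Zhang and Z. Zhang, Global unique solvability of inhomogeneous Navier-Stokes equations with bounded density, {\it Comm. Partial Differential Equations} {\bf 38} (2013), 1208--1234.
\bibitem{SaSc} B. Sandstede and A. Scheel, Absolute and convective instabilities of waves on unbounded and large bounded domains, {\it Phys. D} {\bf 145} (2000), 233--277.
\bibitem{ScSp} P. Schmidt and F. Spitzer, The Toeplitz matrices of an arbitrary Laurent polynomial, {\it Math. Scand.} {\bf 8} (1960), 15--38.
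\bibitem{Simon} B. Simon, {\it Trace Ideals and Their Applications}, 2nd ed., American Mathematical Society, 2005.
\bibitem{SFMJ} D. Sipp, D. Fabre, S. Michelin and L. Jacquin, Stability of a vortex with a heavy core, {\it J. Fluid Mech.} {\bf 526} (2005), 67--76.
\bibitem{Vio} A. Violini, $L^2(\R^2)$ well-posedness and logarithmic Lipschitz regularity for the density patch problem, arXiv:2607.10676.
\bibitem{Vi} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, arXiv:1805.09426, arXiv:1805.09440.
\end{thebibliography}
\end{document}
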